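\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathsf M}
\newcommand{\Sig}{\mathsf{Sig}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}
\title{Schur's exponent conjecture for groups of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schur's exponent conjecture predicts that the exponent of a finite group annihilates its Schur multiplier. For groups of prime exponent $p$ it was known to fail only for $p=5$, through a computer calculation of Vaughan-Lee. We prove that it fails for every prime $p\geq 89$: the largest quotient of exponent $p$ and class $2p-1$ of a surface group of genus at least ten has a multiplier of exponent $p^2$. For these primes, this establishes Havas' conjecture with genus ten in place of genus two, and it shows that the class bound $2p-2$ of Xing and Zheng is sharp. The proof uses no machine computation. It combines the Hopf formula with an identity between iterated integrals of plane paths.
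\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to construct, for every prime $p\geq89$, a finite group $G$ of exponent $p$ whose Schur multiplier $\M(G)=\mathsf H_2(G,\Z)$ has exponent $p^2$. These groups violate the conjecture, traditionally attributed to I.~Schur, that $\exp\M(G)$ divides $\exp G$.

The conjecture holds for powerful $p$-groups \cite{LM}, for metabelian groups of exponent $p$ \cite{Mo} and for $p$-groups of class at most $p$ \cite{AKT}. A counterexample of exponent $4$ was found by A.~J.~Bayes, J.~Kautsky and J.~W.~Wamsley \cite{BKW}. The case of odd exponent stayed open until M.~Vaughan-Lee \cite{VL} computed counterexamples of exponents $5$ and $9$. To describe the first one, let
\[
\Gamma_N=\la a_1,b_1,\dots,a_N,b_N\mid r\ra,\qquad r=[a_1,b_1]\cdots[a_N,b_N],
\]
be the surface group of genus $N$, and let $G_{N,p}$ be its largest quotient of exponent $p$ and nilpotency class at most $2p-1$. Vaughan-Lee's group is $G_{2,5}$, of order $5^{4122}$, and the element of order $25$ in its multiplier is represented by $r$. G.~Havas conjectured that $G_{2,p}$ is a counterexample for every $p>3$ (see \cite[Section 5]{VL}). Extending the results of \cite{VL2} for $p=5,7$, Z.~Xing and S.~Zheng \cite{XZ} recently proved Schur's conjecture for all $p$-groups of class at most $2p-2$, with $p$ odd, and asked whether this bound is sharp for $p>3$. To our knowledge, no counterexample of exponent $p$, and none of class $2p-1$, was known for any $p>5$.

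Our main result (Theorem \ref{main}) is that
\[
\exp\M(G_{N,p})=p^2\qquad\text{for all primes }p\geq89\text{ and all }N\geq10 .
\]
In particular, the question of Xing and Zheng has a positive answer for all $p\geq89$. As in \cite{VL}, the element of order $p^2$ is the class of $r$ in the Hopf formula. We detect it by means of a function on the free group with values in $\Z/p^2$, whose construction has two ingredients.

The first is a function $H$ on a free group whose sums $\sum_{s=0}^{p-1}H(gw^s)$ take a prescribed form of degree $2p-1$ (Proposition \ref{norm}). This is the degree of the relation in groups of exponent $p$ that was discovered by G.~E.~Wall \cite{Wa} and underlies the counterexamples to the Hughes conjecture (see \cite{HV}). We obtain $H$ from a fixed finite list of iterated integrals of plane paths. Their behaviour along the paths $gw^sh$ is determined over the real numbers, independently of $p$, and reduction modulo $p$ takes place only at the end.

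The second ingredient is the supply of free quotients of a surface group, one for each Lagrangian subspace of its first cohomology. The relator $r$ dies in each of them. Nevertheless, a calculation with the symplectic group (Proposition \ref{symplectic}) shows that the functions pulled back from these quotients can be added up so as to make all $p$-th powers central in a Heisenberg group over $\Z/p^2$, while $r$ keeps its order.

Two cases are not settled here. The primes $7\leq p\leq83$ are too small for the clearing of denominators in Proposition \ref{U}. Moreover, the symplectic calculation needs more room than genus two provides, so that Havas' conjecture for the four-generator group $G_{2,p}$ remains open.

\medskip
\noindent\textit{Notations and conventions}. Throughout, $p\geq89$ is a prime, $\K=\F_{p^2}$ and $\Lambda=\Z[1/210]$. We put $[g,h]=ghg^{-1}h^{-1}$. Points of the plane are written $(t,y)$, and $\la(t,y),(t',y')\ra=ty'-yt'$. The standard basis of the plane is $\alpha,\beta$, and the components of a vector $v$ are $v^t,v^y$. For homomorphisms $\ell,m$ from a group to the additive group of $\K$ we set
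\[
(\ell\wedge m)(g,w)=\ell(g)m(w)-m(g)\ell(w).
\]
When $\ell\wedge m$ is multiplied by a polynomial in such homomorphisms, that polynomial is always evaluated at the second argument $w$.

\section{Preliminaries}

This section collects the three classical tools on which the construction relies, in the form in which they will be applied.

\medskip
\noindent\textbf{The Hopf formula}. If $G=F/R$ with $F$ free, then $\M(G)\cong(R\cap[F,F])/[R,F]$, see \cite[Theorem II.5.3]{Br}. Homomorphisms on this quotient can be produced from arbitrary functions on $F$.

\begin{lemma}\label{hopf}
Let $\Theta$ be a function from a group $F$ to an abelian group. Let $R_\Theta$ be the set of those $u\in F$ for which $\kappa(u)=\Theta(guh)-\Theta(gh)$ does not depend on $g,h\in F$. Then $R_\Theta$ is a normal subgroup of $F$, and $\kappa$ is a homomorphism on $R_\Theta$ that vanishes on $[R_\Theta,F]$.
\end{lemma}

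\begin{proof}
For $u,u'\in R_\Theta$ and $f\in F$ one has
\begin{gather*}
\Theta(guu'h)=\Theta(gh)+\kappa(u)+\kappa(u'),\qquad \Theta(gh)=\Theta(gu^{-1}h)+\kappa(u),\\
\Theta(gfuf^{-1}h)=\Theta(gh)+\kappa(u).\qedhere
\end{gather*}
\end{proof}

\noindent\textbf{Fox derivatives}. Functions from a group to $\K$ are extended linearly to the integral group ring, whose augmentation and augmentation ideal are denoted by $\varepsilon$ and $I$. A function has \emph{degree at most $d$} if it vanishes on $I^{d+1}$. Degrees are subadditive under pointwise multiplication, because the diagonal map sends $I^d$ into $\sum_{i+j=d}I^i\otimes I^j$. We call a function $H$ \emph{periodic} if $H(gw^ph)=H(gh)$ for all $g,w,h$.

Let $F$ be free on a finite set $\mathcal X$. The Fox derivatives $\partial_f$, for $f\in\mathcal X$, satisfy $\partial_f(gh)=\partial_fg+g\,\partial_fh$ and map $I^{d+1}$ into $I^d$ \cite{Fox}. For every homomorphism $\nu\colon F\to\K$ one has $\nu(w)=\sum_f\varepsilon(\partial_fw)\nu(f)$.

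\begin{lemma}\label{fox}
For $f\in\mathcal X$, let $H_f\colon F\to\K$ be a periodic function of degree at most $2p-1$ such that
\[
\sum_{s=0}^{p-1}H_f(gw^sh)=K_f(g,w)+\psi_f(w,h)
\]
for some functions $K_f,\psi_f$. Then $\theta(g)=\sum_fH_f(\partial_fg)$ has degree at most $2p$, and there is a function $\phi$ with
\[
\theta(gw^ph)-\theta(gh)=\sum_f\varepsilon(\partial_fw)K_f(g,w)+\phi(w).
\]
\end{lemma}

\begin{proof}
The bound on the degree is clear. For the formula, apply $H_f$ to
\[
\partial_f(gw^ph)-\partial_f(gh)=g(1+w+\dots+w^{p-1})\partial_fw+g(w^p-1)\partial_fh .
\]
The last term is killed by periodicity.
\end{proof}

\noindent\textbf{Iterated integrals}. A \emph{path} over a commutative $\Lambda$-algebra $B$ is a finite sequence $g=(v_1,\dots,v_j)$ of vectors in $B^2$, called its steps. Paths are multiplied by concatenation. The \emph{signature} of $g$ is
\[
\Sig(g)=\exp(v_1)\cdots\exp(v_j),
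\]
computed in the tensor algebra of $B^2$ modulo tensors of length greater than $8$. Its coefficients are the \emph{iterated integrals} of $g$. For $B=\R$ they are the usual iterated integrals of $dt$ and $dy$ along the polygon that starts at the origin and has the given steps \cite{Ch}. The running point of this polygon is denoted by $z=(t,y)$.

\begin{definition}
A \emph{covariant of weight $d$} is a function of paths, with values in a symmetric power of the plane, which is polynomial over $\Lambda$ in the iterated integrals, homogeneous of degree $d$ in the steps, and $\mathsf{SL}_2(\R)$-equivariant on real paths. Scalar covariants are called \emph{invariants}.
\end{definition}

The basic examples are the endpoint $x$ and the invariant $c=\int\la z,dz\ra$, which satisfies $c(gh)=c(g)+c(h)+\la x(g),x(h)\ra$.

A \emph{line} is a family of paths $gw^sh$, where $s=0,1,2,\dots$. Since $\Sig(w^s)=\sum_{i\leq8}\binom si(\Sig(w)-1)^i$, the restriction of a covariant to a line is a polynomial in $s$, whose coefficients are polynomials over $\Lambda$ in the steps of $g,w,h$. In particular, we write
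\begin{equation}\label{line}
x(gw^sh)=x_0+sX,\qquad c(gw^sh)=c_0+s\gamma,\qquad \omega=\la X,x_0\ra,
\end{equation}
where $X=x(w)$ and
\begin{equation}\label{gamma}
\gamma=\la x(g),X\ra+c(w)+\la X,x(h)\ra .
\end{equation}

\section{On the leading coefficients of covariants}\label{leading}

In this section we construct covariants whose leading coefficients along a line do not depend on the shape of $w$. We work with a real line which is \emph{horizontal}, in the sense that $X=(1,0)$. Then $x_0=(t_0,\omega)$ for some $t_0$.

Every word occurring in $\Sig(w)-1$ contains the letter $\alpha$. Hence an iterated integral in which $dt$ occurs $j$ times has degree at most $j$ in $s$. It follows that the value of a covariant $P$ on the image of $gw^sh$ under $(t,y)\mapsto(t/s,y)$ has a \emph{limit} $\overline P$ as $s\to\infty$. Limits are compatible with products and contractions, and $\overline x=\alpha+\omega\beta$. By homogeneity and equivariance, an invariant of weight $2j$ equals $\overline Ps^j+O(s^{j-1})$ on the line. Similarly, a vector covariant of weight $2j+1$ with limit $A\alpha+B\beta$ equals
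\begin{equation}\label{growth}
\big(As^{j+1}+O(s^j),\ Bs^j+O(s^{j-1})\big).
\end{equation}

The copies of $w$ in $gw^sh$ are horizontal translates of each other. Writing $\int_w$ for the integral over one of them, we put
\[
a=\int_wy\,dt,\qquad b=\omega-a,\qquad k=\frac32\int_w(y-a)^2dt,\qquad l=\int_w(y-a)^3dt .
\]
We shall also use the abbreviations
\begin{gather*}
n=ab,\qquad W=\omega^2,\qquad\sigma=2k+n,\\
T=10k+3n,\qquad D=6n-4k,\qquad E=2W-D .
\end{gather*}

\begin{lemma}\label{basic}
One has $\gamma=b-a$. There are invariants of weights $2,4,6,8$ with limits
\[
\gamma,\qquad\sigma,\qquad2\gamma k+l,\qquad2k\sigma-\gamma l,
\]
and vector covariants $e,f,f',e'$ of weights $3,5,5,7$ with limits
\[
\overline e=\omega\overline x-E\beta,\quad\overline f=8k\overline x+\omega T\beta,\quad\overline{f'}=(4l-\gamma\sigma)\beta,\quad\overline{e'}=k\overline e+k(D-W)\beta .
\]
\end{lemma}

\begin{proof}
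Define invariants $q_j$ of weight $2j$ and vector covariants $\xi_j$ of weight $2j+1$ by
\[
q_0=1,\qquad\xi_j=\int q_j\,dz,\qquad q_{j+1}=\int\la\xi_j,dz\ra,
\]
the integrands being evaluated on the initial part of the path. Thus $\xi_0=x$ and $q_1=c$. For a formal variable $\epsilon$, the series $q=\sum q_j\epsilon^j$ and $\xi=\sum\xi_j\epsilon^j$ satisfy $d\xi=q\,dz$ and $dq=\epsilon\la\xi,dz\ra$. Put $\tilde y=y-a$ and consider the column vector $v$ with entries
\[
v_1=\epsilon\xi^t,\qquad v_2=q-\tilde yv_1,\qquad v_3=\xi^y-\tilde yq+\tfrac12\tilde y^2v_1 .
\]
When $v$ is differentiated the terms in $dy$ cancel, and one finds
\[
dv=\epsilon\begin{pmatrix}\tilde y&1&0\\-\frac32\tilde y^2&-2\tilde y&-1\\ \tilde y^3&\frac32\tilde y^2&\tilde y\end{pmatrix}v\,dt .
\]
The transport matrices of this equation along $g$ and $h$ are $1+O(\epsilon)$. Along each copy of $w$ the transport matrix is the same, and equals $1+\epsilon\mathbf B+O(\epsilon^2)$ with
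\[
\mathbf B=\begin{pmatrix}0&1&0\\-k&0&-1\\ l&k&0\end{pmatrix}.
\]
The initial value of $v$ is $v^0=(0,1,a)$. At the end of the path, the coefficient of $\epsilon^j$ in $v$ is therefore $\mathbf B^jv^0s^j/j!+O(s^{j-1})$, where
\begin{gather*}
\mathbf Bv^0=(1,-a,k),\qquad\mathbf B^2v^0=(-a,\,-2k,\,l-ak),\\
\mathbf B^3v^0=(-2k,\,2ak-l,\,-al-2k^2),\qquad\mathbf B^4v^0=(2ak-l,\,4k^2+al,\,*).
\end{gather*}
At that point $\tilde y=b$, so that $q=v_2+bv_1$ and $\xi^y=v_3+bv_2+\frac12b^2v_1$. This gives
\[
\gamma=\overline q_1=b-a,\quad-2\overline q_2=\sigma,\quad-6\overline q_3=2\gamma k+l,\quad24\overline q_4=2k\sigma-\gamma l,
\]
as well as
\begin{align*}
\overline\xi_1&=-\tfrac12a\,\alpha+(k-n+\tfrac12b^2)\beta,\\
\overline\xi_2&=-\tfrac13k\,\alpha+\tfrac12(l-ak-2bk-\tfrac12nb)\beta,\\
\overline\xi_3&=\tfrac1{24}(2ak-l)\alpha+\tfrac16(-\omega l-2k^2+2nk-b^2k)\beta .
\end{align*}

Reading the steps of a path in the opposite order reverses the words in its signature, so it turns a covariant $P$ into a covariant $P^{\mathrm{rev}}$. On horizontal lines it replaces $(a,b,k,l)$ by $(b,a,k,-l)$. Set $\xi_j^\pm=\frac12(\xi_j\pm(-1)^j\xi_j^{\mathrm{rev}})$. From $a^2+b^2=\gamma^2+2n$ we get
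\begin{align*}
\overline{\xi_1^-}&=-\tfrac14\omega\alpha+(k-\tfrac12n+\tfrac14\gamma^2)\beta,&
\overline{\xi_2^+}&=-\tfrac13k\alpha-\tfrac18\omega(6k+n)\beta,\\
\overline{\xi_3^-}&=\tfrac1{24}\omega k\alpha+\tfrac16k(n-2k-\tfrac12\gamma^2)\beta,&
\overline{\xi_2^-}&=\tfrac18(4l-\gamma\sigma)\beta .
\end{align*}
Since $W=\gamma^2+4n$, we can take $e=-4\xi_1^-$, $f=-24\xi_2^+$, $f'=8\xi_2^-$ and $e'=24\xi_3^-$.
\end{proof}

\begin{lemma}\label{forms}
Every homogeneous polynomial of degree $j\geq2$ in $W,n,k$ over $\Lambda$ is the limit of an invariant of weight $4j$.
\end{lemma}

\begin{proof}
Give $\gamma,\sigma,k,l$ the weights $2,4,4,6$; all the operations below respect weights. The limits of invariants form a $\Lambda$-algebra $\mathcal S$. It contains the four elements listed in Lemma \ref{basic} and $\la\overline x,\overline{f'}\ra=4l-\gamma\sigma$. Hence it contains $\gamma,\sigma,l,\gamma k$ and $\sigma k$. It also contains
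\[
\la\overline e,\overline f\ra=WT+8kE\qquad\text{and}\qquad\la\overline x,\overline f\ra^2=WT^2 .
\]
Regard these as polynomials in $\gamma,\sigma,k$. Modulo $\gamma$ and $\sigma$ one has $W\equiv-8k$, $T\equiv4k$ and $E\equiv0$, so that they reduce to $-32k^2$ and $-128k^3$. The first one shows that $k^2\in\mathcal S$, and the second one then shows that $k^3\in\mathcal S$. Thus $\mathcal S$ contains every monomial in $\gamma,\sigma,k$, except possibly $k$. It remains to note that $W$ and $n$ are linear combinations of $\gamma^2,\sigma,k$.
\end{proof}

We can now obtain the three covariants needed in the next section.

\begin{proposition}\label{pure}
There are invariants $P_4,P_6$ of weights $8,12$ and a vector covariant $Q$ of weight $23$ such that, on every horizontal line,
\[
\overline P_4=\omega^4,\qquad\overline P_6=\omega^6,\qquad\overline Q=\omega^{11}(\alpha-\omega\beta).
\]
\end{proposition}

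\begin{proof}
The invariants $P_4$ and $P_6$ are provided by Lemma \ref{forms}. To construct $Q$ we use the cubic covariant
\[
C=-\frac1{30}\int\la z-\tfrac12x,dz\ra\,(z-\tfrac12x)^3 .
\]
Close up the path by its chord, and take $x/2$ as the origin. By Green's formula, $-C$ is the integral of $z^3/6$ over the plane against the winding number. Equivalently, $C$ is the part of degree $3$ in $\alpha,\beta$ of the formal series $\beta^{-1}\oint e^{t\alpha+y\beta}dt$. Consequently $\overline C$ is the part of degree $3$ of
\[
\frac{\mathsf s(\alpha)\,\mathsf m(\beta)-\mathsf s(\overline x)}\beta,\qquad
\mathsf s(\alpha)=\int_{-1/2}^{1/2}e^{t\alpha}dt,\qquad\mathsf m(\beta)=\int_we^{(y-\omega/2)\beta}dt .
\]
Here $\mathsf s(\alpha)=1+\alpha^2/24+\alpha^4/1920+\cdots$, and the coefficient of $\beta^2$ in $\mathsf m(\beta)$ is $k/3+\gamma^2/8=(2E-W)/24$. Substituting $\alpha=\overline x-\omega\beta$, we find $\overline C=\sum_iA_i\overline x^{\,i}\beta^{3-i}$ with
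\[
A_1=\frac{\omega(W-5E)}{720},\qquad A_2=\frac{2W+5E}{1440},\qquad A_3=-\frac\omega{480}.
\]
The value of $A_0$ will not matter. The identity $\la e,x\ra v=\la e,v\ra x-\la x,v\ra e$, valid for all vectors $v$, yields invariants $O_i$ with $\la e,x\ra^3C=\sum_iO_ix^ie^{3-i}$. As $\la\overline e,\overline x\ra=E$ and $E\beta=\omega\overline x-\overline e$, we have
\[
\overline O_1=3\omega A_0+EA_1,\qquad\overline O_3=\omega^3A_0+WEA_1+\omega E^2A_2+E^3A_3 .
\]
It follows that
\[
720\,(3\overline O_3-W\overline O_1)=\omega E(2W^2-7WE+3E^2)=\omega ED(W-3E).
\]

Let $J=\la x,f\ra$, so that $\overline J=\omega T$. We then have four identities:
\begin{equation}\label{four}
\begin{aligned}
\overline J\,\overline x-T\overline e&=TE\,\beta,\\
\overline{e'}-k\overline e&=k(D-W)\,\beta,\\
\overline J\,\overline f-8k\overline J\,\overline x&=WT^2\beta,\\
720(3\overline O_3-W\overline O_1)\overline x-ED(W-3E)\overline e&=E^2D(W-3E)\,\beta .
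\end{aligned}
\end{equation}
Let $\mathfrak a$ be the homogeneous ideal of $\Lambda[W,n,k]$ generated by the four coefficients of $\beta$ on the right. Using $D+E=2W$ and $D=2T-24k$, we see successively that $\mathfrak a$ contains
\begin{gather*}
kTW=kTE+Tk(D-W),\qquad WTD=2WT^2-24kTW,\\
2W^2T=WTD+WTE,\qquad W^2D(D-W)=W^2(2T-24k)(D-W).
\end{gather*}
Modulo $D-W$ one has $E^2(W-3E)\equiv-2W^3$. Multiplying the fourth generator by $W^2$, we conclude that $W^5D\in\mathfrak a$.

Now $\omega^{11}(\alpha-\omega\beta)=W^5\overline e-W^5D\beta$. By \eqref{four}, this is a linear combination of the limits of
\[
e,\quad e',\quad Jx,\quad Jf,\quad O_1x,\quad O_3x,
\]
with coefficients in $\Lambda[W,n,k]$ that are homogeneous of degrees $5,4,4,3,3,2$. These six covariants have weights $3,7,7,11,11,15$. Replacing each coefficient by an invariant as in Lemma \ref{forms} gives $Q$.
\end{proof}

In what follows we also write $P_{12}=\frac12\la Q,x\ra$. This is an invariant of weight $24$ with limit $\omega^{12}$.

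\section{Functions with prescribed sums along lines}\label{sums}

The aim of this section is to control a second coefficient along lines. The covariant $Q$ splits the endpoint $x$ into a long, almost horizontal, vector and a short one. We integrate in the coordinates defined by these two vectors in order to correct the error in the direction of the long one.

Consider a horizontal line with $\omega\neq0$, and let $s$ be large. Put
\[
\delta=P_{12}\,(P_4/P_6)^{11/2}=\omega\big(s+d+O(s^{-1})\big),
\]
where the second equality fixes the sign of the square root and defines $d$. If $B_j$ is the coefficient of $s^{j-1}$ in $P_j$, then
\begin{equation}\label{d}
d=\omega^{-12}B_{12}+\tfrac{11}2(\omega^{-4}B_4-\omega^{-6}B_6).
\end{equation}
Define the vectors
\[
\rho=\delta Q/P_{12},\qquad L=\tfrac12(x+\rho),\qquad S=\tfrac12(x-\rho).
\]
They depend on the whole path $gw^sh$, and $\la L,S\ra=\frac12\la\rho,x\ra=\delta$. The running point can be written $z=\tau L+\upsilon S$, where
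\[
\tau=\la z,S\ra/\delta,\qquad\upsilon=\la L,z\ra/\delta .
\]
Both coordinates are $0$ at the beginning of the path and $1$ at its end. With $\varphi(\tau)=\tau^2(1-\tau)^2$, we set
\[
I_1=\int\varphi(\tau)(\upsilon-\tfrac12)\,d\upsilon,\qquad I_2=\int\varphi(\upsilon)(\tau-\tfrac12)\,d\tau,\qquad Z=I_1L+I_2S .
\]

\begin{lemma}\label{frame}
Let $Y=\gamma x_0-c_0X$. As $s\to\infty$, one has
\[
c\rho/\delta-120Z=\omega^{-1}(\gamma Xs-Y+\gamma dX)+O(s^{-1}).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{pure} and \eqref{growth}, there are numbers $\rho_0,\eta$ with
\[
\rho^t=s+\rho_0+O(s^{-1}),\qquad\rho^y=-\omega\big(1+\eta s^{-1}+O(s^{-2})\big).
\]
The equality $\la\rho,x\ra=2\delta$ gives $2d=\rho_0+t_0+\eta$. The first component of $c\rho/\delta$ is $\omega^{-1}(\gamma s+c_0+\gamma\rho_0-\gamma d)+O(s^{-1})$, and the second is $-\gamma+O(s^{-1})$. Hence
\[
c\rho/\delta=\omega^{-1}(\gamma Xs-Y+\gamma dX-\gamma\eta X)+O(s^{-1}).
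\]
Moreover,
\[
L=\Big(s+O(1),\,-\frac{\omega\eta}{2s}+O(s^{-2})\Big),\qquad S=\big(O(1),\,\omega+O(s^{-1})\big).
\]
It is therefore enough to prove that
\begin{equation}\label{estimates}
I_1=-\frac{\gamma\eta}{120\,\omega s}+O(s^{-2}),\qquad I_2=O(s^{-1}).
\end{equation}

We have $\tau=\Delta t+\Delta'y$, with constants $\Delta=s^{-1}+O(s^{-2})$ and $\Delta'=O(s^{-1})$. In particular, the total variation of $\tau$ is $O(s^{-1})$ on $g$, on $h$ and on each copy of $w$. From $y=\tau L^y+\upsilon S^y$ we obtain
\[
\upsilon=\upsilon_0+\zeta\tau,\qquad\upsilon_0=\frac y{S^y},\qquad\zeta=-\frac{L^y}{S^y}=\frac\eta{2s}+O(s^{-2}).
\]
Let $f_1,f_2$ be polynomials. Since $\int_wf_2(y/\omega)\,dy=0$, summation over the copies of $w$ gives the Riemann sum estimate
\begin{equation}\label{riemann}
\int f_1(\tau)f_2(\upsilon)\,d\tau=\int_0^1f_1(\tau)\,d\tau\cdot\int_wf_2(y/\omega)\,dt+O(s^{-1}),
\end{equation}
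and the same holds with $\upsilon_0$ in place of $\upsilon$. The choice $f_1=\tau-\frac12$ proves the estimate for $I_2$.

Put $\psi(\upsilon)=\frac12(\upsilon-\frac12)^2$. Integration by parts gives
\begin{align*}
I_1&=-\int\varphi'(\tau)\psi(\upsilon)\,d\tau\\
&=-\int\varphi'(\tau)\psi(\upsilon_0)\,d\tau-\zeta\int\tau\varphi'(\tau)(\upsilon_0-\tfrac12)\,d\tau+O(s^{-2}).
\end{align*}
We claim that the first integral in the last line is $O(s^{-2})$. This is true for the contributions of $g$ and $h$, where $\varphi'(\tau)=O(s^{-1})$. As $\upsilon_0$ depends only on $y$, the rest is the integral, over the first copy of $w$, of $\psi(\upsilon_0)\,d\tau$ multiplied by
\[
\sum_{j=0}^{s-1}\varphi'(\tau+j\Delta)=\frac{\varphi(\tau+s\Delta)-\varphi(\tau)}\Delta-\frac{\varphi'(\tau+s\Delta)-\varphi'(\tau)}2+O(\Delta).
\]
Here we have used the Euler--Maclaurin formula. On the first copy, $\tau=O(s^{-1})$ and $\tau+s\Delta=1+O(s^{-1})$. Since $\varphi$ has double zeros at $0$ and $1$, the sum is $O(s^{-1})$, which proves the claim.

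Finally, $\int_0^1\tau\varphi'(\tau)\,d\tau=-1/30$ and $\int_w(y/\omega-\frac12)\,dt=-\gamma/(2\omega)$. By \eqref{riemann} we get $I_1=-\zeta\gamma/(60\omega)+O(s^{-2})$, which is \eqref{estimates}.
\end{proof}

The next result is the only place where the full strength of the assumption $p\geq89$ is used.

\begin{proposition}\label{U}
There is a vector covariant $U$ of weight $2p-1$ whose restriction to any line over $\K$ has the form
\[
U(gw^sh)=\omega^{p-2}\big(\gamma Xs^p-(\gamma x_0-c_0X)s^{p-1}\big)+(\text{terms of lower degree in }s).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{frame}, on a real horizontal line with $\omega\neq0$ we have
\begin{equation}\label{expansion}
\delta^{p-1}(c\rho/\delta-120Z)=\omega^{p-2}\big(\gamma Xs^p+(-Y+p\gamma dX)s^{p-1}\big)+O(s^{p-2}).
\end{equation}
We shall replace the left-hand side by a covariant without changing this expansion.

The vectors $L/\delta$ and $S/\delta$ are $\frac12(x/\delta\pm Q/P_{12})$. Thus $Z/\delta$ is a polynomial of degree at most $7$ in $x/\delta$ and $Q/P_{12}$, whose coefficients are $\Lambda$-linear combinations of iterated integrals. Changing $\delta$ into $-\delta$ interchanges $L$ with $S$ and $\tau$ with $\upsilon$, so it leaves $Z$ unchanged. Hence only terms of odd degree in $x/\delta$ occur. The left-hand side of \eqref{expansion} is therefore a sum
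\[
\sum_{i\text{ odd},\ i+j\leq7}\delta^{p-i}P_{12}^{-j}\,U_{ij},
\]
where $i,j\geq0$ and $U_{ij}$ is a vector covariant of weight $2i+24j-1$. The term $c\rho/\delta=cQ/P_{12}$ contributes to $U_{11}$.

Each coefficient $\delta^{p-i}P_{12}^{-j}$ is a Laurent monomial in $P_4,P_6,P_{12}$. Its degree in $s$ is the even number $m=p-i-12j\geq p-73\geq16$. It can be written as
\[
P\cdot(P_6^2/P_4^3)^{n_1}(P_{12}/P_4^3)^{n_2},\qquad n_1,n_2\in\Z,
\]
with $P=P_4^{m/4}$ or $P=P_4^{(m-6)/4}P_6$. In both cases $P_4^3$ divides $P$. We replace the coefficient by the invariant
\[
P\cdot\big(1+n_1(P_6^2/P_4^3-1)+n_2(P_{12}/P_4^3-1)\big).
\]
Both fractions are $1+O(s^{-1})$, so that this changes the coefficient by $O(s^{m-2})$. By \eqref{growth}, we have $U_{ij}=O(s^{p-m})$. The resulting covariant $U$ has weight $2p-1$, and it still has the expansion on the right-hand side of \eqref{expansion}.

By equivariance, this expansion of $U$ holds on every real line with $\omega\neq0$, with $d$ given by \eqref{d}. Now $\omega^{p-2}d$ is a polynomial over $\Lambda$ in the steps of $g,w,h$. Comparing coefficients of $s$ gives polynomial identities over $\Lambda$ in the steps, since the condition $\omega\neq0$ is dense (after inserting zero steps, if necessary). These identities can be specialized to $\K$, where the term containing $d$ vanishes.
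\end{proof}

\begin{proposition}\label{norm}
Let $F$ be a free group and let $\lambda,\mu\colon F\to\K$ be homomorphisms. There is a periodic function $H\colon F\to\K$ of degree at most $2p-1$ such that
\[
\sum_{s=0}^{p-1}H(gw^sh)=\big(\lambda^{p-2}\mu^{p-1}\,\lambda\wedge\mu\big)(g,w)+\psi(w,h)
\]
for some function $\psi$.
\end{proposition}

\begin{proof}
Associate a path with each word by sending a letter $f^{\pm1}$ to the step $\pm(\lambda(f),\mu(f))$. Its signature depends only on the element of $F$ represented by the word. Thus covariants become functions on $F$, and $x=(\lambda,\mu)$. They are periodic, being polynomial along lines. An iterated integral of length $j$ has degree at most $j$, so that a covariant of weight $d$ has degree at most $d$. We take
\[
H=-c\,\lambda^{p-2}\mu^{p-1}-U^y .
\]

Write $x_0=(\lambda_0,\mu_0)$ and $X=(\lambda_1,\mu_1)$, so that $\omega=\lambda_1\mu_0-\mu_1\lambda_0$. Since $\binom{p-1}j=(-1)^j$ in $\K$, the coefficients of $s^{p-2}$ and $s^{p-1}$ in
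\[
(\lambda_0+s\lambda_1)^{p-2}(\mu_0+s\mu_1)^{p-1}
\]
are $\mu_0\omega^{p-2}$ and $-\mu_1\omega^{p-2}$. The coefficient of $s^{p-1}$ in $c\lambda^{p-2}\mu^{p-1}$ is thus $\omega^{p-2}(\gamma\mu_0-c_0\mu_1)$. By Proposition \ref{U}, it cancels against that of $U^y$.

Hence $H(gw^sh)$ has degree at most $2p-2$ in $s$ and no term in $s^{p-1}$. The sum $\sum_{s\in\F_p}s^j$ is $-1$ if $j$ is a positive multiple of $p-1$, and $0$ otherwise. Therefore $\sum_sH(gw^sh)=\gamma\lambda_1^{p-2}\mu_1^{p-1}$, and we conclude by \eqref{gamma}.
\end{proof}

\section{Realizable forms on a surface group}\label{surface}

We now pass from free groups to the surface group $\Gamma=\Gamma_{10}$. Let $F$ be the free group on $a_1,b_1,\dots,a_{10},b_{10}$. The space $\mathsf{Hom}(\Gamma,\K)$ carries the symplectic form
\[
\{\ell,m\}=\sum_i\big(\ell(a_i)m(b_i)-\ell(b_i)m(a_i)\big).
\]
It is stable under the Frobenius map $\ell\mapsto\ell^p$, and $\{\ell^p,m^p\}=\{\ell,m\}^p$.

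Let $B$ be a symplectic form on $\K^{10}$. Its trace $B+B^p$ is a symplectic form over $\F_p$ on a space of dimension $20$. We identify this space with $\Gamma/[\Gamma,\Gamma]\Gamma^p$ in such a way that the $a_i,b_i$ form a symplectic basis. Let $V$ be the space of $\K$-linear forms on $\K^{10}$. After extension of scalars to $\K$, the trace form becomes the orthogonal sum of $B$ and $B^p$. Dually,
\begin{equation}\label{orthogonal}
\mathsf{Hom}(\Gamma,\K)=V\perp V^p .
\end{equation}
In particular, $V$ is a symplectic space of dimension $10$ over $\K$.

\begin{definition}
A function $\Phi\colon\Gamma\times\Gamma\to\K$ is \emph{realizable} if there are functions $\theta,\phi\colon\Gamma\to\K$, with $\theta$ of degree at most $2p$, such that
\[
\theta(gw^ph)-\theta(gh)=\Phi(g,w)+\phi(w)\qquad\text{for all }g,w,h\in\Gamma .
\]
\end{definition}

The realizable functions form a vector space over $\K$. The following lemma supplies two families of them.

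\begin{lemma}\label{families}
The following functions are realizable:
\begin{itemize}
\item[1)] $\nu\,\ell^{p-2}m^{p-1}\,\ell\wedge m$, whenever $\ell,m,\nu$ lie in an isotropic subspace of $V$;
\item[2)] $m^{p-1}\,\ell\wedge m$, whenever $\ell,m\in\mathsf{Hom}(\Gamma,\K)$ satisfy $\{\ell,m\}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
1) Let $\mathcal L\subseteq V$ be isotropic. By \eqref{orthogonal}, the space $\mathcal L+\mathcal L^p$ is isotropic. It is stable under the Frobenius map, hence contained in the $\K$-span of a Lagrangian subspace of $\mathsf{Hom}(\Gamma,\F_p)$. Every element of $\mathsf{Sp}_{20}(\Z)$ is induced by an automorphism of $\Gamma$ \cite[Theorem 6.4]{FM}. This group maps onto $\mathsf{Sp}_{20}(\F_p)$, which is transitive on Lagrangian subspaces. We may therefore assume that $\ell,m,\nu$ vanish on all the $b_i$. They then factor through the quotient of $\Gamma$ by the $b_i$, which is free on the $a_i$. On this free group, take the function $H$ of Proposition \ref{norm} for the pair $(\ell,m)$, and apply Lemma \ref{fox} with $H_{a_i}=\nu(a_i)H$. The pullback of $\theta$ to $\Gamma$ has the required property.

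2) We may assume that $m\neq0$. The function $H=-\ell m^{p-1}$ satisfies
\[
\sum_{s=0}^{p-1}H(gw^sh)=m(w)^{p-2}\,(\ell\wedge m)(gh,w).
\]
For each generator $f$ of $F$ put $H_f=m(f)H+\Psi_f$, where $\Psi_f$ is a polynomial of degree at most $p-1$ in $\ell,m$, to be chosen below. The sum $\sum_s\Psi_f(gw^sh)$ depends only on $w$. Thus Lemma \ref{fox} gives a function $\theta$ on $F$ with the required differences, and it remains to make it factor through $\Gamma$.

In the group ring of $F/[F,F]$ one has $\partial_{a_i}r=1-b_i$ and $\partial_{b_i}r=a_i-1$. Hence
\[
\theta(grh)-\theta(gh)=\sum_i\big(H_{b_i}(ga_i)-H_{b_i}(g)-H_{a_i}(gb_i)+H_{a_i}(g)\big).
\]
If all the $\Psi_f$ are zero, the right-hand side is a polynomial of degree at most $p-1$ in $\ell(g),m(g)$. Its part of degree $p-1$ is $-\{\ell,m\}m(g)^{p-1}=0$. A difference operator in a nonzero direction maps the polynomials of degree at most $p-1$ onto those of degree at most $p-2$. Since $m$ is nonzero on some generator, one of the $\Psi_f$ can be chosen so that the right-hand side vanishes.
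\end{proof}

\subsection{A computation with the symplectic group}
We regard the expressions in 1) of Lemma \ref{families} as elements of $V\otimes\Sym^{2p-1}V$, with $\ell\wedge m=\ell\otimes m-m\otimes\ell$ and with polynomials multiplying the second factor. Let $\A$ be their span. Every element of $\A$ defines a realizable function. We shall repeatedly use the identity
\begin{equation}\label{plucker}
\ell_2\,(\ell_1\wedge\ell_3)-\ell_3\,(\ell_1\wedge\ell_2)=\ell_1\,(\ell_2\wedge\ell_3).
\end{equation}

Since $|\K|>2p$, a subspace that contains all the values on $\K$ of a polynomial of degree at most $2p$ contains its coefficients. The space $\A$ is stable under $\mathsf{Sp}(V)$. Consequently, if $1+t\mathsf X$ is symplectic for all $t\in\K$, then $\A$ is stable under the derivation induced by $\mathsf X$.

\begin{lemma}\label{isotropic}
Let $\mathcal L\subseteq V$ be isotropic. Then $f\,u\wedge u'\in\A$ for all $u,u'\in\mathcal L$ and $f\in\Sym^{2p-2}\mathcal L$.
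\end{lemma}

\begin{proof}
Let $\mathcal K$ be the span of the elements $\ell^{p-2}m^{p-1}\ell\wedge m$, with $\ell,m\in\mathcal L$. Replace $m$ by $m+tu$ and take the coefficient of $t$. By \eqref{plucker}, this gives
\[
\ell^{p-1}m^{p-2}\,m\wedge u\in\mathcal K\qquad\text{for all }\ell,m,u\in\mathcal L .
\]
Replacing $\ell$ by $\ell+tm$ in the same way, we get $\ell^{p-2}m^{p-1}m\wedge u\in\mathcal K$. Replacing $m$ by $m+tu'$ in this last element, we get
\[
\ell^{p-2}\big(m^{p-1}\,u'\wedge u-m^{p-2}u'\,(m\wedge u)\big)\in\mathcal K .
\]
Subtract the same expression with $u$ and $u'$ interchanged. By \eqref{plucker}, the result is $\ell^{p-2}m^{p-1}u'\wedge u$. Since $\ell\mathcal K\subseteq\A$, we obtain $\ell^{p-1}m^{p-1}u\wedge u'\in\A$. The lemma follows, because the $(p-1)$-st powers span $\Sym^{p-1}\mathcal L$.
\end{proof}

Fix a symplectic basis $(\lambda,\mu),(u_1,v_1),\dots,(u_4,v_4)$ of $V$, with $\{\lambda,\mu\}=\{u_i,v_i\}=1$. We describe a derivation by listing its nonzero values on this basis. All those used below preserve $\A$, by the observation preceding Lemma \ref{isotropic}.

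\begin{proposition}\label{symplectic}
The element $\lambda^{p-1}\mu^{p-1}\,\lambda\wedge\mu$ belongs to $\A$.
\end{proposition}

\begin{proof}
The argument has two steps.

We first show that $\lambda^i\mu^jq\,u_1\wedge u_2\in\A$ for every homogeneous $q\in\K[u_3,u_4]$ of degree $n=2p-2-i-j$. We use induction on $i+j$. If $j=0$, this is Lemma \ref{isotropic}. The same lemma applies if $i+j<p$, as $\lambda^i\mu^j$ is then a combination of powers of linear forms in $\lambda,\mu$. Otherwise $n<p$, and $q$ is a combination of powers of linear forms. After a symplectic change of the last two basis pairs, we may assume that $q=u_3^n$. The derivation $u_4\mapsto\mu$, $\lambda\mapsto v_4$ sends $\lambda^i\mu^{j-1}u_4u_3^n$ to
\[
\lambda^i\mu^ju_3^n+i\,\lambda^{i-1}\mu^{j-1}u_4v_4u_3^n .
\]
If $i>0$, the second summand is a multiple of the image of $\lambda^{i-1}\mu^{j-1}u_4^2u_3^n$ under the derivation $u_4\mapsto v_4$. Both derivations kill $u_1\wedge u_2$, and the induction is complete. In particular,
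\[
f\,u_1\wedge u_2\in\A,\qquad\text{where }f=\lambda^{p-1}\mu^{p-1}.
\]

For the second step, apply to this element the derivation $u_1\mapsto v_2$, $u_2\mapsto v_1$. This gives
\begin{equation}\label{primitive}
f\,(u_1\wedge v_1-u_2\wedge v_2)\in\A .
\end{equation}
Applying instead the derivation $u_2\mapsto\mu$, $\lambda\mapsto v_2$, we obtain $f\,u_1\wedge\mu+v_2f_\lambda\,u_1\wedge u_2$, where the subscripts on $f$ denote partial derivatives. The derivation $u_1\mapsto\lambda$, $\mu\mapsto-v_1$ sends this to
\begin{multline*}
f\,\lambda\wedge\mu-f\,u_1\wedge v_1-f_\mu v_1\,(u_1\wedge\mu)\\
-f_\lambda v_2\,(u_2\wedge\lambda)-f_{\lambda\mu}v_1v_2\,(u_1\wedge u_2)\in\A .
\end{multline*}
Let $\mathsf J_i$ be the symplectic transformation $u_i\mapsto v_i$, $v_i\mapsto-u_i$ which fixes the other basis vectors. By \eqref{plucker}, the operator $\frac12(1+\mathsf J_i)$ sends $v_i(u_i\wedge\ell)$ to $\frac12\ell\,(u_i\wedge v_i)$ whenever $\mathsf J_i$ fixes $\ell$. We apply $\frac14(1+\mathsf J_2)(1+\mathsf J_1)$ to the element above. The first two terms are unchanged. The last term is first sent to $-\frac12f_{\lambda\mu}u_2v_2\,(u_1\wedge v_1)$, and then to $0$. Since $\lambda f_\lambda=\mu f_\mu=-f$ in characteristic $p$, the third and fourth terms become $\frac12f\,u_1\wedge v_1$ and $\frac12f\,u_2\wedge v_2$. Hence
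\[
f\,\lambda\wedge\mu-\tfrac12f\,(u_1\wedge v_1-u_2\wedge v_2)\in\A,
\]
and \eqref{primitive} completes the proof.
\end{proof}

\section{The Schur multiplier of $G_{N,p}$}

In this last section we deduce that a bilinear form which does not vanish on the relator is realizable, and we use it to compute the order of $r$ in the Hopf formula.

\begin{proposition}\label{bilinear}
There are an alternating form $\Omega$ on $\Gamma/[\Gamma,\Gamma]\Gamma^p$ with $\sum_i\Omega(a_i,b_i)=1$, and functions $\theta,\phi\colon\Gamma\to\F_p$ with $\theta$ of degree at most $2p$, such that
\[
\theta(gw^ph)-\theta(gh)=\Omega(g,w)+\phi(w)\qquad\text{for all }g,w,h\in\Gamma .
\]
\end{proposition}

\begin{proof}
Expanding both sides, one checks the following equality of functions on $\Gamma\times\Gamma$:
\[
\lambda^p\wedge\mu^p=\mu^{p-1}\,(\lambda^p\wedge\mu)-\lambda^{p-1}\,(\mu^p\wedge\lambda)-\lambda^{p-1}\mu^{p-1}\,(\lambda\wedge\mu).
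\]
The first two terms on the right are realizable by \eqref{orthogonal} and 2) of Lemma \ref{families}. The third one is realizable by Proposition \ref{symplectic}. So $\lambda^p\wedge\mu^p$ is realizable, and
\[
\sum_i(\lambda^p\wedge\mu^p)(a_i,b_i)=\{\lambda,\mu\}^p=1 .
\]
It now suffices to compose all the functions with an $\F_p$-linear map $\K\to\F_p$ that sends $1$ to $1$.
\end{proof}

For the matching upper bounds we use \cite[Theorem 1.1]{XZ}. It states that, for a nontrivial finite $p$-group $G$ of class $j$ with $p$ odd, $\exp\M(G)$ divides $\exp G$ if $j\leq2p-2$, and divides $(\exp G)^{1+\lceil\log_p((j+1)/(2p-1))\rceil}$ in general. The failure of Schur's conjecture does not depend on this result.

\begin{theorem}\label{main}
Let $p\geq89$ be a prime and let $N\geq10$. Then $G_{N,p}$ is a finite group of exponent $p$ and class $2p-1$, and
\[
\exp\M(G_{N,p})=p^2 .
\]
An element of order $p^2$ is given by the class of the relator $r$.
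\end{theorem}

\begin{proof}
A finitely generated nilpotent group of exponent $p$ is finite. Suppose first that $N=10$. Then $G_{N,p}=F/R$, where $R$ is the normal subgroup generated by $r$, by all $p$-th powers and by the term $\gamma_{2p}(F)$ of the lower central series.

Take $\Omega,\theta,\phi$ as in Proposition \ref{bilinear}, and lift $\Omega$ to an alternating form $\widetilde\Omega$ on $F/[F,F]=\Z^{20}$. Mapping $F$ to the corresponding Heisenberg group gives a function $\Theta_1\colon F\to\Z$ with
\[
\Theta_1(gh)=\Theta_1(g)+\Theta_1(h)+\widetilde\Omega(g,h).
\]
It satisfies $\Theta_1(r)=2\sum_i\widetilde\Omega(a_i,b_i)\equiv2\pmod p$, it vanishes on $\gamma_3(F)$, and
\[
\Theta_1(gw^ph)-\Theta_1(gh)=p\big(\Theta_1(w)+\widetilde\Omega(g,w)-\widetilde\Omega(h,w)\big).
\]
Let $g^\circ\in\{0,\dots,p-1\}^{20}$ be the vector congruent modulo $p$ to the image of $g$, and put $\Theta_2(g)=\widetilde\Omega(g^\circ,g)$. Then
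\[
\Theta_2(gw^ph)-\Theta_2(gh)\equiv p\big(\widetilde\Omega(g,w)+\widetilde\Omega(h,w)\big)\pmod{p^2}.
\]

We apply Lemma \ref{hopf} to the function
\[
\Theta=\Theta_1+\Theta_2-2p\,\theta\colon F\longrightarrow\Z/p^2 .
\]
By Proposition \ref{bilinear} and the two formulas above,
\[
\Theta(gw^ph)-\Theta(gh)=p\,\Theta_1(w)-2p\,\phi(w),
\]
so that $R_\Theta$ contains all $p$-th powers. Since $\Theta_2$ and $\theta$ factor through $\Gamma$, we have $r\in R_\Theta$, and $\kappa(r)=\Theta_1(r)$ is a unit of $\Z/p^2$. Finally, let $u\in\gamma_{2p}(F)$. Then $u-1\in I^{2p}$, and so $g(u-1)h\equiv u-1$ modulo $I^{2p+1}$. It follows that $\Theta(guh)-\Theta(gh)=-2p\,\theta(u-1)$, whence $u\in R_\Theta$.

Thus $R\subseteq R_\Theta$, and $\kappa$ induces a homomorphism
\[
\M(G_{10,p})\cong\frac{R\cap[F,F]}{[R,F]}\longrightarrow\Z/p^2
\]
which sends the class of $r$ to a generator. For $N>10$, we compose $\Theta$ with the homomorphism of free groups that kills $a_i$ and $b_i$ for $i>10$, and the same conclusion follows. In all cases, the order of the class of $r$ is divisible by $p^2$.

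By the result of \cite{XZ} quoted above, the class of $G_{N,p}$ cannot be smaller than $2p-1$, and $\exp\M(G_{N,p})$ divides $p^2$.
\end{proof}

\begin{remark}
Theorem \ref{main} and \cite[Theorem 1.1]{XZ} together determine, for every prime $p\geq89$, the least nilpotency class of a finite $p$-group that violates Schur's exponent conjecture: it is $2p-1$. Since groups of exponent $p$ are regular, the conjecture also fails for regular $p$-groups at each of these primes.
\end{remark}

\end{document}
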